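\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
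\newtheorem{remark}{Remark}

\begin{document}

\title[Asymptotic pairs for random homeomorphisms]
{Asymptotic pairs for random homeomorphisms:\\ a topological invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a family of homeomorphisms of a compact metric space has no
common invariant probability measure, then almost every random composition of
them contracts a Cantor set to diameter zero. Nothing else is assumed about
the maps or the space. More generally, for a cocycle of homeomorphisms over any
measure-preserving map, we construct conditional measures on the stable classes
whose entropy is the sum of the fibre entropy and the Furstenberg entropy. Thus
countable stable classes force both entropies to vanish. This unifies the
Blanchard--Host--Ruette theorem on asymptotic pairs with the invariance
principle of Ledrappier and Avila--Viana, and frees the latter from smoothness.
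For bi-Lipschitz maps we also bound the Hausdorff dimension of the stable
classes from below.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a compact metric space with distance $d$, and all measures
are Borel probability measures. A \emph{random system} on $X$ consists of a
measure-preserving map $\theta$ of a standard probability space $(\Omega,\PP)$,
in general not invertible, and a Borel map $\omega\mapsto g_\omega$ from
$\Omega$ to $\Homeo(X)$. We write
$g^n_\omega=g_{\theta^{n-1}\omega}\circ\dots\circ g_\omega$. The two main
examples are the iterates of one homeomorphism, where $\Omega$ is a point, and
a random walk, where the successive maps are independent with the same law.

Two points $x,y$ are \emph{asymptotic} along $\omega$ if
$d(g^n_\omega x,g^n_\omega y)\to0$ as $n\to+\infty$. The set $W(\omega,x)$ of
all such $y$ is the \emph{stable class} of $x$. Let $m$ be a measure on
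$\Omega\times X$, with marginal $\PP$ and fibre measures $m_\omega$, that is
invariant under $F(\omega,x)=(\theta\omega,g_\omega x)$. It has a \emph{fibre
entropy} $h$, which is the Kolmogorov--Sinai entropy when $\Omega$ is a point.
It also has a \emph{Furstenberg entropy}
$$
\varphi=\int D(g_\omega m_\omega\,\|\,m_{\theta\omega})\,d\PP(\omega)\ ,
$$
where $D$ is the Kullback--Leibler divergence. One has $\varphi=0$ exactly when
$g_\omega m_\omega=m_{\theta\omega}$ almost surely. For a stationary measure of
a random walk, this says that the measure is invariant.

Blanchard, Host and Ruette \cite{BHR} proved that for one homeomorphism and an
ergodic measure with $h>0$, almost every stable class is uncountable. So a
trace of the stable foliation of a hyperbolic map survives without any
smoothness. Their theorem was given a converse in \cite{DL}, was made relative
to an invertible factor in \cite{Z}, and was extended to amenable groups in
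\cite{HXY} and \cite{DW}. In all this work the asymptotic pairs come from
positive entropy of an invariant measure. An action of a non-amenable group
need not have any invariant measure.

In smooth dynamics the lack of an invariant measure is itself a source of
contraction. The \emph{invariance principle} says that $\varphi>0$ forces a
negative Lyapunov exponent. It is due to Furstenberg \cite{F1} and Ledrappier
\cite{L2} for matrices, and to Baxendale \cite{Ba}, Crauel \cite{C} and Avila
and Viana \cite{AV} for diffeomorphisms. In class $C^{1+\alpha}$, Pesin theory
then provides stable manifolds; in class $C^1$ this step fails \cite{BCS}.
Contraction with less regularity is known for conformal $C^1$ systems \cite{DK}
and, by a theorem of Malicet \cite{M}, for homeomorphisms of the circle. These
results depend on the conformal structure or on the cyclic order.

Here we show that no such structure is needed, and that the two mechanisms are
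two terms of one formula. Our main result, Theorem~\ref{thm:main}, gives the
following.

\smallskip
\emph{Every invariant measure of a random system has conditional measures
carried by uniformly contracted compact sets, and the entropy of these
conditional measures is $h+\varphi$. If the measure is ergodic and
$h+\varphi>0$, almost every point lies in a Cantor set $K$ with
$\diam g^n_\omega K\to0$.}
\smallskip

In particular, homeomorphisms without a common invariant measure almost surely
contract a Cantor set when they are composed at random
(Proposition~\ref{prop:walk}). To our knowledge this is new even for $C^1$
diffeomorphisms of a surface. It strengthens, for metric spaces, Furstenberg's
theorem that a distal action has an invariant measure \cite{F2}, which provides
only a proximal pair. We also show that stable classes are dense in every
compact model of a boundary of a random walk. Finally, for bi-Lipschitz maps of
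a compact subset of $\R^q$, stable classes have Hausdorff dimension at least
$(h+\varphi)/\chi$, where $\chi$ is the strongest rate of contraction
(Proposition~\ref{prop:dim}). This contains the smooth invariance principle for
ergodic measures.

Section~\ref{sec:back} fixes the notation and proves a lemma on the remote
future of a finite partition. In Section~\ref{sec:pred} we identify $h+\varphi$
as the uncertainty about the present position of a point when the future maps
and its future itinerary are known. Section~\ref{sec:exist} contains the
construction of the conditional measures and the main theorem. Random walks are
treated in Section~\ref{sec:walks}, and dimension in Section~\ref{sec:dim}.

Several ideas are borrowed. Observing finer and finer partitions after longer
and longer delays is the method of Rokhlin and Sinai \cite{RS}, which
\cite{BHR} applied to asymptotic pairs. The entropy formula has smooth
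relatives: the leafwise entropies of \cite{LY}, the relations between entropy,
folding entropy and stable entropy in \cite{Sh} and \cite{WZ}, and the entropy
criterion for invariance in \cite{TY}. The difficulty here is that one cannot
work relatively to the invertible extension of the base. For a boundary the
past maps determine the point, so the relative theory sees nothing. We must
condition on the future maps alone. They form a $\sigma$-algebra that is not
invariant and may have infinite entropy, and Lemma~\ref{lem:remote} is designed
for this situation.

\section{Background}\label{sec:back}

\subsection{Partitions and information}

Let $T$ be an invertible measure-preserving map of a standard probability
space. All $\sigma$-algebras are taken modulo null sets, and a finite partition
is identified with the algebra it generates. For a finite partition $\CQ$ and a
set $J$ of integers put $\CQ^J=\bigvee_{n\in J}T^{-n}\CQ$, and let
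$\CQ^-=\CQ^{[1,\infty)}$. A $\sigma$-algebra $\CF$ is \emph{subinvariant} if
$T^{-1}\CF\subset\CF$. In that case $T^n\CF$ increases to an invariant
$\sigma$-algebra $\CF^T$.

For a finite partition $\CR$, the conditional entropy $H(\CR\mid\CF)$ is
continuous along monotone sequences of $\sigma$-algebras $\CF$. The
\emph{conditional mutual information} of two $\sigma$-algebras is
$$
I(\CG;\CH\mid\CF)=\sup_{\CR\subset\CG\text{ finite}}
\bigl(H(\CR\mid\CF)-H(\CR\mid\CF\vee\CH)\bigr)\ .
$$
When $\CG$ is finite the supremum is attained at $\CR=\CG$. Put
$D(\alpha\|\beta)=\int\log\frac{d\alpha}{d\beta}\,d\alpha$ if
$\alpha\ll\beta$, and $D(\alpha\|\beta)=+\infty$ otherwise. We use the
following classical facts; see \cite{Gr}, \cite{Wy}.
\begin{itemize}
\item $I(\CG;\CH\mid\CF)$ is symmetric in $\CG$ and $\CH$. It is non-decreasing
in $\CG$ and continuous along increasing sequences of $\CG$. It does not change
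when $\CG$ is replaced by $\CG\vee\CF$.
\item (Chain rule) $I(\CG\vee\CG';\CH\mid\CF)=I(\CG';\CH\mid\CF)+
I(\CG;\CH\mid\CF\vee\CG')$.
\item Let $\CF\subset\CH$, and let $\xi$ be a random point of $X$ with
conditional laws $\alpha$ given $\CH$ and $\beta$ given $\CF$. Then
$I(\sigma(\xi);\CH\mid\CF)=\E\,D(\alpha\|\beta)$.
\end{itemize}

\subsection{The remote future of a finite partition}

The next Lemma is classical when $H(T\CF\mid\CF)$ is finite \cite{R}. We need
it without this assumption.

\begin{lemma}\label{lem:remote}
Let $\CF$ be subinvariant, and let $\CQ$ and $\CR$ be finite partitions with
$\CR\subset\CF^T$. Then
$$
\lim_{k\to\infty}H(\CR\mid\CF\vee\CQ^{[k,\infty)})=H(\CR\mid\CF)\ .
$$
\end{lemma}

\begin{proof}
The sequence is non-decreasing and bounded above by $H(\CR\mid\CF)$.

\emph{Step 1: the case $T\CF=\CR\vee\CF$.} Here
$\CR^{[i+1,n]}\vee T^{-n}\CF=T^{-i}\CF$ for $0\le i\le n$. Put $\CV=\CR\vee\CQ$
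and $c=H(\CV\mid\CQ^-\vee\CF)$. Revealing $T^{-n}\CV,\dots,T^{-1}\CV$ in this
order and using invariance of the measure, we get
\begin{gather*}
H(\CV^{[1,n]}\mid T^{-n}\CF)=\sum_{k=0}^{n-1}H(\CV\mid\CQ^{[1,k]}\vee\CF)
=nc+o(n)\ ,\\
H(\CV^{[1,n]}\mid T^{-n}\CF\vee\CQ^{[n+1,\infty)})=nc\ .
\end{gather*}
Thus $I(\CV^{[1,n]};\CQ^{[n+1,\infty)}\mid T^{-n}\CF)=o(n)$. This quantity is
at least
$$
I(\CR^{[1,n]};\CQ^{[n+1,\infty)}\mid T^{-n}\CF)
=\sum_{i=1}^nI(T^{-i}\CR;\CQ^{[n+1,\infty)}\mid T^{-i}\CF)
=\sum_{k=1}^nI(\CR;\CQ^{[k,\infty)}\mid\CF)\ .
$$
The terms of the last sum are non-increasing in $k$, so they tend to $0$.

\emph{Step 2: the case $\CR\subset T\CF$.} We encode the information in $T\CF$
that is not in $\CF\vee\CR$ as independent noise, and add this noise to $\CF$
at all times.

Take the product of the system with the Bernoulli shift on $[0,1]^\Z$, with
uniform coordinates $v_n=v_0\circ T^n$. This does not affect the statement. Let
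$\xi$ be a real random variable generating $T\CF$, and let $\Phi$ be its
conditional distribution function given $\CF\vee\CR$. Put
$$
u_0=(1-v_0)\,\Phi(\xi-)+v_0\,\Phi(\xi)\ ,\qquad u_n=u_0\circ T^n\ .
$$
This is the distributional transform \cite{Ru}: conditionally on $\CF\vee\CR$
the variable $u_0$ is uniform, and $\xi=\inf\{t;\Phi(t)\ge u_0\}$ almost
surely. Hence the subinvariant $\sigma$-algebra
$\CF'=\CF\vee\sigma(u_n;n\in\Z)$ satisfies $T\CF'=\CR\vee\CF'$.

Let $\CG=\CF\vee\sigma(v_n;n\ge1)$, which is subinvariant. The variable $u_0$
is $T\CG$-measurable and independent of $\CG\vee\CR$. So for $n\ge1$ the
variable $u_n$ is $\CG$-measurable, while $u_{-n}$ is independent of $T^n\CG$.
The latter contains $\CG\vee\CR$ and $\sigma(u_0,\dots,u_{-n+1})$. By
induction, $\sigma(u_n;n\le0)$ is independent of $\CG\vee\CR$. Therefore
$$
H(\CR\mid\CF')\ge H(\CR\mid\CG\vee\sigma(u_n;n\le0))=H(\CR\mid\CG)
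=H(\CR\mid\CF)\ .
$$
Now $H(\CR\mid\CF\vee\CQ^{[k,\infty)})\ge
H(\CR\mid\CF'\vee\CQ^{[k,\infty)})$, and by Step 1 the right side tends to
$H(\CR\mid\CF')$.

\emph{Step 3: the general case.} If $\CR\subset T^p\CF$ with $p\ge1$, apply
Step 2 to the map $T^p$ and the partition $\CQ^{[0,p-1]}$. For a general
$\CR\subset\CF^T$ and $\epsilon>0$, there are $p$ and a finite
$\CR'\subset T^p\CF$ with $H(\CR\mid\CR')+H(\CR'\mid\CR)<\epsilon$. Then
$|H(\CR\mid\CH)-H(\CR'\mid\CH)|<\epsilon$ for every $\CH$, and the result
follows.
\end{proof}

\subsection{Random systems}

From now on we fix a random system and an $F$-invariant measure $m$ with
marginal $\PP$. It is not assumed to be ergodic. Let $T$ be the natural
extension of $(\Omega\times X,F,m)$, that is, the shift on the space of
bi-infinite orbits $z_n=(\omega_n,x_n)$, $n\in\Z$. Functions of $z=(\omega,x)$
are viewed as functions of $z_0$. The $\sigma$-algebras
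$$
\CW=\sigma(\omega_0)\ \subset\ \CB=\sigma(\omega_0,x_0)
$$
are subinvariant. Since the maps $g_\omega$ are invertible,
$\CB=\CW\vee T^{-n}\CB$ for all $n\ge0$.

\begin{definition}
A $\sigma$-algebra $\CF$ is \emph{admissible} if it is subinvariant and
$\CW\subset\CF\subset\CB$. We then denote by $h(\CF)$ the entropy of $T$
relative to $\CF^T$, and put $\varphi(\CF)=I(\CB;T\CF\mid\CF)$.
\end{definition}

For admissible $\CF$, let $\kappa^\CF_z$ be the conditional law of $x_0$ given
$\CF$. The conditional law of $x_n$ is $g^n_\omega\kappa^\CF_z$ given $\CF$,
and it is $\kappa^\CF_{F^nz}$ given $T^{-n}\CF$. Consequently
\begin{equation}\label{eq:div}
\int D(g^n_\omega\kappa^\CF_z\,\|\,\kappa^\CF_{F^nz})\,dm(z)
=I(\CB;T^n\CF\mid\CF)
=\sum_{k=0}^{n-1}I(\CB;T^{k+1}\CF\mid T^k\CF)=n\varphi(\CF)\ .
\end{equation}
The last equality holds because $\CB\vee T^k\CF=T^k\CB$. As
$\kappa^\CW_z=m_\omega$, the Furstenberg entropy is $\varphi=\varphi(\CW)$. The
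fibre entropy is $h=h(\CW)$. Both may be infinite.

We also fix finite Borel partitions $\CP_1\prec\CP_2\prec\cdots$ of $X$ such
that the elements of $\CP_j$ have diameter at most $1/j$. They are viewed as
partitions of the natural extension through $x_0$, so that $\CW\vee\CP_j$
increases to $\CB$.

\section{Prediction and Furstenberg entropy}\label{sec:pred}

\subsection{A formula for $h+\varphi$}

The following identity is akin to the conservation law for directed information
\cite{MM}. The point is that no information escapes to infinity.

\begin{lemma}\label{lem:balance}
For every subinvariant $\CF$ and every finite partition $\CQ$,
$$
H(\CQ\mid\CQ^-\vee\CF)=H(\CQ\mid\CQ^-\vee\CF^T)
+I(\CQ^{[0,\infty)};T\CF\mid\CF)\ .
$$
\end{lemma}

\begin{proof}
By telescoping, invariance of the measure and the chain rule,
\begin{align*}
H(\CQ\mid\CQ^-\vee\CF)-H(\CQ\mid\CQ^-\vee T^n\CF)
&=\sum_{k=0}^{n-1}I(\CQ;T^{k+1}\CF\mid\CQ^-\vee T^k\CF)\\
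&=\sum_{k=0}^{n-1}I(T^{-k}\CQ;T\CF\mid\CQ^{[k+1,\infty)}\vee\CF)\\
&=I(\CQ^{[0,n-1]};T\CF\mid\CQ^{[n,\infty)}\vee\CF)\ .
\end{align*}
By symmetry the last expression equals
$$
\sup_{\CR\subset T\CF\text{ finite}}
\bigl(H(\CR\mid\CF\vee\CQ^{[n,\infty)})-H(\CR\mid\CF\vee\CQ^{[0,\infty)})\bigr)\ .
$$
Each difference is non-decreasing in $n$, so the limit in $n$ commutes with the
supremum. By Lemma~\ref{lem:remote} the limit is
$I(T\CF;\CQ^{[0,\infty)}\mid\CF)$.
\end{proof}

\begin{proposition}\label{prop:formula}
For every admissible $\CF$,
$$
h(\CF)+\varphi(\CF)=\sup_{\CQ\subset\CB\text{ finite}}H(\CQ\mid\CQ^-\vee\CF)
=\lim_{j\to\infty}H(\CP_j\mid\CP_j^-\vee\CF)\ .
$$
In particular $\varphi(\CF)\le h+\varphi$.
\end{proposition}

\begin{proof}
For $\CQ\subset\CB$, the two terms on the right in Lemma~\ref{lem:balance} are
at most $h(\CF)$ and $\varphi(\CF)$ respectively. Now take $\CQ=\CP_j$. The
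first term tends to $h(\CF)$ by the relative Kolmogorov--Sinai theorem. The
second is at least $I(\CP_j\vee\CF;T\CF\mid\CF)$, which tends to
$\varphi(\CF)$. For the last assertion, note that the supremum can only
increase when $\CF$ is replaced by $\CW$.
\end{proof}

For a finite partition $\CQ\subset\CB$ we write
$$
s(\CQ)=H(\CQ\mid\CQ^-\vee\CW)\ ,\qquad\text{so that}\qquad
h+\varphi=\lim_{j\to\infty}s(\CP_j)\ .
$$

\begin{remark}
Consider the simple random walk on the free group of rank $2$, acting on its
boundary with the uniform measure, and let $\CQ$ be the first letter. The
itinerary of $x$ records the direction of $x$ as seen from each vertex that the
walk visits. The first letter remains unknown only if the walk never returns,
which has probability $2/3$, and $x$ is outside the branch it enters, which has
probability $3/4$. So $s(\CQ)=\frac12\log3$. This is the Furstenberg entropy of
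the action, whose fibre entropy is $0$.
\end{remark}

\subsection{The deterministic factor}

Let $\Pi$ be the $\sigma$-algebra generated by the finite partitions
$\CD\subset\CB$ with $s(\CD)=0$. When $\Omega$ is a point it is the Pinsker
factor.

\begin{lemma}\label{lem:pi}
\begin{itemize}
\item[(i)] $\Pi$ is admissible.
\item[(ii)] For every finite $\CR\subset\CB$ one has
$H(\CR\mid\CR^-\vee\Pi)=s(\CR)$. In particular $\CR\subset\Pi$ if and only if
$s(\CR)=0$.
\item[(iii)] For every finite $\CQ\subset\CB$ one has
$\bigcap_{k\ge0}(\Pi\vee\CQ^{[k,\infty)})=\Pi$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $s$ vanishes on finite partitions contained in $\CW$, and
$s(T^{-1}\CD)=H(\CD\mid\CD^-\vee T\CW)\le s(\CD)$.

(ii) If $s(\CD)=0$, then $T^{-i}\CD\subset\CW\vee\CD^{[i+1,\infty)}$ for all
$i\ge0$. By induction
\begin{equation}\label{eq:tail}
\CD\subset\CW\vee\CD^{[k,\infty)}\quad\text{for all }k\ge0\ .
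\end{equation}
Lemma~\ref{lem:remote}, applied to $\CF=\CR^-\vee\CW$, then gives
$$
s(\CR)\ge H(\CR\mid\CR^-\vee\CW\vee\CD)
\ge\lim_{k\to\infty}H(\CR\mid\CR^-\vee\CW\vee\CD^{[k,\infty)})=s(\CR)\ .
$$
Since $s(\CD\vee\CD')\le s(\CD)+s(\CD')$, some increasing sequence of such
partitions $\CD$ generates $\Pi$. Pass to the limit along it.

(iii) Let $\CR$ be a finite partition contained in the intersection. By (ii)
and Lemma~\ref{lem:remote},
$s(\CR)=\lim_kH(\CR\mid\CR^-\vee\Pi\vee\CQ^{[k,\infty)})=0$.
\end{proof}

\section{Existence of asymptotic pairs}\label{sec:exist}

\subsection{Construction of a stable $\sigma$-algebra}

Given integers $1\le k_1<k_2<\cdots$, define for $n\ge0$ the admissible
$\sigma$-algebras
$$
\CS_n=\Pi\vee\bigvee_{j\ge1}\CP_j^{[k_j+n,\infty)}\ ,\qquad\CS=\CS_0\ .
$$
Thus $\CS$ determines the orbit up to an error $1/j$ from time $k_j$ on. We
show that it determines little else if the delays grow fast enough.

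\begin{lemma}\label{lem:constr}
The integers $k_j$ can be chosen so that $\bigcap_{n\ge0}\CS_n=\Pi$ and
$\varphi(\CS)=h+\varphi$.
\end{lemma}

\begin{proof}
Put $\CS_{j,n}=\Pi\vee\bigvee_{i\le j}\CP_i^{[k_i+n,\infty)}$. We choose $k_j$
and auxiliary integers $n_j$ by induction, in such a way that for all $i\le j$
\begin{align}
H(\CP_i\mid\CS_{j,n_i})&>H(\CP_i\mid\Pi)-1/i\ ,\label{eq:a}\\
H(\CP_i\mid\CP_i^-\vee\CS_{j,0})&>s(\CP_i)-1/i\ .\label{eq:b}
\end{align}

Suppose that this is done up to $j-1$, and let $i<j$. Each of the
$\sigma$-algebras $\CF=\CS_{j-1,n_i}$ and $\CF=\CP_i^-\vee\CS_{j-1,0}$ is
subinvariant and satisfies $\CP_i\subset\CF^T$. By Lemma~\ref{lem:remote} with
$\CQ=\CP_j$, the finitely many strict inequalities with $i<j$ remain true at
rank $j$ if $k_j$ is large enough. Fix such a $k_j$.

For $i=j$, observe that
$\Pi\subset\CS_{j,n}\subset\Pi\vee\CP_j^{[n+1,\infty)}$. So the left side of
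\eqref{eq:b} equals $s(\CP_j)$, by Lemma~\ref{lem:pi}~(ii). By
Lemma~\ref{lem:pi}~(iii), $\CS_{j,n}$ decreases to $\Pi$ as $n\to\infty$, so
\eqref{eq:a} holds for $n_j$ large enough. This ends the induction.

Let $\CT=\bigcap_n\CS_n$, so that $\Pi\subset\CT\subset\CB$. Letting
$j\to\infty$ in \eqref{eq:a} gives $I(\CP_i;\CT\mid\Pi)\le1/i$. The left side
increases with $i$ to $I(\CB;\CT\mid\Pi)$, which is therefore $0$. Hence
$H(\CR\mid\Pi)=0$ for every finite $\CR\subset\CT$, and $\CT=\Pi$.

Letting $j\to\infty$ in \eqref{eq:b} gives
$$
s(\CP_i)-1/i\le H(\CP_i\mid\CP_i^-\vee\CS)\le s(\CP_i)\ .
$$
By Proposition~\ref{prop:formula}, $h(\CS)+\varphi(\CS)=h+\varphi$. Finally
$\CS^T$ contains $\CW$ and every $\CP_j$. So it is the whole $\sigma$-algebra
of the natural extension, and $h(\CS)=0$.
\end{proof}

\subsection{Conditional measures on stable classes}

We keep this choice of $\CS$ and write $\kappa_z=\kappa^\CS_z$.

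\begin{theorem}\label{thm:main}
Let $m$ be an invariant measure of a random system on a compact metric space,
with fibre entropy $h$ and Furstenberg entropy $\varphi$. The conditional
measures $\kappa_z$ have the following properties.
\begin{itemize}
\item[(i)] There is a sequence of numbers $\rho_n\to0$ such that, for
$m$-almost every $z=(\omega,x)$, one has
$x\in\supp\kappa_z\subset\supp m_\omega$ and
$$
\diam g^n_\omega(\supp\kappa_z)\le\rho_n\quad\text{for all }n\ge0\ .
$$
\item[(ii)] $\displaystyle\int D(g_\omega\kappa_z\,\|\,\kappa_{Fz})\,dm(z)
=h+\varphi$.
\item[(iii)] If $h+\varphi>0$, then $\kappa_z$ is atomless for all $z$ in an
invariant set of positive measure. If $h+\varphi=0$, then $\kappa_z$ is almost
surely a Dirac mass.
\item[(iv)] For $m$-almost every $z$, the closure of the stable class $W(z)$
contains $\supp\kappa^\Pi_z$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) A random point lies almost surely in the support of its conditional law.
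Since $\CW\subset\CS$, almost every $\kappa_z$ is carried by $\supp m_\omega$.

For $l\ge0$, the $\sigma$-algebra $\CS_l$ contains $\CW$ and the partitions
$T^{-n}\CP_j$ with $n\ge k_j+l$. So $\kappa^{\CS_l}_z$ is almost surely carried
by the set
\begin{equation}\label{eq:atom}
\bigl\{y;\ \CP_j(g^n_\omega y)=\CP_j(g^n_\omega x)
\text{ for all }j\ge1\text{ and }n\ge k_j+l\bigr\}\ \subset\ W(z)\ ,
\end{equation}
where $\CP_j(\cdot)$ denotes the element of $\CP_j$ containing a point. Take
$l=0$ and use the continuity of $g^n_\omega$. This gives (i), with $\rho_n=1/j$
for $k_j\le n<k_{j+1}$ and $\rho_n=\diam X$ for $n<k_1$.

(ii) This follows from \eqref{eq:div} and Lemma~\ref{lem:constr}.

(iii) For measures $\alpha,\beta$ on $X$, put
$\langle\alpha,\beta\rangle=\sum_y\alpha\{y\}\beta\{y\}$. Fix $n\ge1$, and let
$\alpha=g^n_\omega\kappa_z$ and $\beta=\kappa_{F^nz}$. We compute the
expectation of $\beta\{x_n\}$ in two ways, by conditioning on $\CS$ and on
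$T^{-n}\CS$. This gives
$\E\langle\alpha,\beta\rangle=\E\langle\beta,\beta\rangle$. Also
$\E\langle\alpha,\alpha\rangle=\E\langle\kappa_z,\kappa_z\rangle
=\E\langle\beta,\beta\rangle$, because $g^n_\omega$ is one-to-one and $m$ is
invariant. Hence
$$
\E\sum_y\bigl(\alpha\{y\}-\beta\{y\}\bigr)^2=0\ .
$$
So $\alpha$ and $\beta$ have almost surely the same atoms, with the same
masses.

For $n\ge k_j$ the measure $\alpha$ is carried by one element of $\CP_j$. Thus
almost surely all the atoms of $\kappa_{F^nz}$ lie in one element of $\CP_j$.
By invariance of $m$ the same is true of $\kappa_z$. As $j$ is arbitrary,
$\kappa_z$ has almost surely at most one atom.

Let $A=\{(\omega,x);\kappa_{(\omega,x)}\{x\}>0\}$. The case $n=1$ shows that
$A$ is invariant, so $s(\{A,A^c\})=0$ and $A\in\Pi\subset\CS$. The total mass
of the atoms of $\kappa_z$ is the conditional probability of $A$ given $\CS$.
It is therefore $1$ on $A$ and $0$ outside $A$. So $\kappa_z$ is a Dirac mass
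on $A$ and is atomless outside $A$.

If $m(A)=1$, then $\CS=\CB$ and $h+\varphi=\varphi(\CS)=0$. Conversely, if
$h+\varphi=0$, then $\Pi=\CB$ by Proposition~\ref{prop:formula}, and so
$\CS=\CB$.

(iv) Since $\CS_l$ decreases to $\Pi$, the martingale theorem shows that
$\kappa_z^{\CS_l}\to\kappa_z^\Pi$ weakly, almost surely. By \eqref{eq:atom}
these measures are carried by $W(z)$, so their limit is carried by its closure.
\end{proof}

\begin{corollary}[Topological invariance principle]\label{cor:ip}
If the stable class of $m$-almost every point is countable, then
$g_\omega m_\omega=m_{\theta\omega}$ almost surely and $h=0$.

If $m$ is ergodic and one of these two conclusions fails, then for $m$-almost
every $(\omega,x)$ there is a Cantor set $K$ with $x\in K\subset\supp m_\omega$
and $\diam g^n_\omega K\le\rho_n$ for all $n$.
\end{corollary}

\begin{proof}
The support of an atomless measure on $X$ is a perfect compact set. Such a set
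contains a Cantor set through each of its points. Apply parts (i) and (iii) of
Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
By Proposition~\ref{prop:formula}, no admissible $\sigma$-algebra gives a
larger value in (ii). The Corollary has no pointwise converse, as the Dirac
mass at an attracting fixed point shows. On the circle Malicet \cite{M} obtains
more, namely an interval that is contracted exponentially fast. In general no
open set need be contracted: take the product of any random system with
rotations of a circle.
\end{remark}

\section{Random walks}\label{sec:walks}

Let $G$ be a Polish group acting continuously on $X$, for instance a countable
group or $\Homeo(X)$ itself. Let $\mu$ be any measure on $G$; there is no
moment or entropy condition. We take $\Omega=G^\N$ with the shift $\theta$ and
$\PP=\mu^{\otimes\N}$, and $g_\omega$ is the first coordinate of $\omega$.

A measure $\nu$ on $X$ is \emph{stationary} if $\nu=\int g\nu\,d\mu(g)$.
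Equivalently, $m=\PP\otimes\nu$ is $F$-invariant. The stationary measures form
a non-empty compact convex set, and $m$ is ergodic when $\nu$ is an extreme
point of it \cite{K1}; we then call $\nu$ ergodic. Here
$\varphi=\int D(g\nu\|\nu)\,d\mu(g)$. The stabilizer of $\nu$ is closed, so
$\varphi=0$ if and only if $\nu$ is invariant under $\supp\mu$.

\subsection{Actions without an invariant measure}

\begin{proposition}\label{prop:walk}
Let $\nu$ be an ergodic stationary measure that is not invariant under
$\supp\mu$. There is a sequence $\rho_n\to0$ such that, for
$\PP\otimes\nu$-almost every $(\omega,x)$, the point $x$ lies in a Cantor set
$K\subset\supp\nu$ with $\diam g^n_\omega K\le\rho_n$ for all $n$.

In particular, if the elements of $\supp\mu$ have no common invariant measure,
then almost every $\omega$ contracts a Cantor set.
\end{proposition}

\begin{proof}
Apply Corollary~\ref{cor:ip} to $m=\PP\otimes\nu$. For the second assertion,
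use any ergodic stationary measure.
\end{proof}

If a group of homeomorphisms is distal, let $\mu$ give positive mass to each
element of a countable dense subset of it, and none to the rest. All stable
classes are then singletons. So every stationary measure is invariant, and we
recover the existence of an invariant measure \cite{F2} without the structure
theorem for distal flows.

\subsection{Factor maps and boundaries}

The first part of the next result extends Proposition 2 of \cite{BHR}.

\begin{proposition}\label{prop:factor}
Let $\pi\colon X\to Y$ be a continuous equivariant map onto another compact
metric $G$-space.
\begin{itemize}
\item[(i)] Suppose that, for almost every $\omega$, the map $\pi$ is constant
on each stable class. Then every stationary measure on $Y$ is invariant under
$\supp\mu$ and has fibre entropy $0$.
\item[(ii)] Suppose that, for almost every $\omega$, each stable class meets
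each fibre of $\pi$ in a countable set. Let $\nu$ be a stationary measure on
$X$, with conditional measures $\nu_y$ on the fibres. Then $g\nu_y=\nu_{gy}$
for $\mu\otimes\pi\nu$-almost every $(g,y)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) A stationary measure on $Y$ is the image of a stationary measure $\nu$ on
$X$. Indeed, take any lift $\nu'$ and a weak limit point of the averages of the
measures $\mu^{*n}*\nu'$. Let $m=\PP\otimes\nu$. By \eqref{eq:atom}, $\pi(x_0)$
is $\CS_l$-measurable for every $l$, hence $\Pi$-measurable. So
$s(\pi^{-1}\CQ)=0$ for every finite Borel partition $\CQ$ of $Y$. This number
equals $s(\CQ)$ computed in the system on $Y$.
Proposition~\ref{prop:formula} gives $h+\varphi=0$ for that system.

(ii) Use the base $(\Omega\times Y,\PP\otimes\pi\nu)$ with the map
$(\omega,y)\mapsto(\theta\omega,g_\omega y)$, and keep the same maps $g_\omega$
on $X$. The image of $\PP\otimes\nu$ under
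$(\omega,x)\mapsto((\omega,\pi x),x)$ is invariant, and its fibre measures are
the $\nu_y$. By Theorem~\ref{thm:main}~(i), almost every $\supp\kappa_z$ lies
in one stable class and one fibre of $\pi$, so it is countable. By
Theorem~\ref{thm:main}~(iii), the Furstenberg entropy of this system is $0$.
\end{proof}

Recall that $(X,\nu)$ is a \emph{$\mu$-boundary} if $\nu$ is stationary and
$\gamma_1\cdots\gamma_n\nu$ converges almost surely to a Dirac mass, where the
$\gamma_i$ are independent with law $\mu$. Every compact metric model of the
Poisson boundary of a countable group is an example. Boundaries behave like the
$K$-systems of Corollary 3 in \cite{BHR}, although their fibre entropy is $0$.

\begin{proposition}\label{prop:boundary}
If $(X,\nu)$ is a $\mu$-boundary of full support, then $\PP\otimes\nu$-almost
every stable class is dense in $X$.
\end{proposition}

\begin{proof}
The conditional law of $x_0$ given $T^n\CW$ is
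$g_{\omega_{-1}}\cdots g_{\omega_{-n}}\nu$, which converges to a Dirac mass.
Hence $\CB\subset\CW^T$. If $s(\CD)=0$, then Lemma~\ref{lem:remote} and
\eqref{eq:tail} give
$$
H(\CD\mid\CW)=\lim_{k\to\infty}H(\CD\mid\CW\vee\CD^{[k,\infty)})=0\ .
$$
Thus $\Pi=\CW$ and $\kappa^\Pi_z=\nu$. Apply Theorem~\ref{thm:main}~(iv).
\end{proof}

\section{Stable classes have positive dimension}\label{sec:dim}

In this section $X$ is a compact subset of $\R^q$ with the Euclidean distance,
and $m$ is an ergodic invariant measure of a random system on $X$ with
$\int\log^+\Lip(g_\omega^{-1})\,d\PP<\infty$. For $z=(\omega,x)$, let
$L_{n,r}(z)$ be the least $L\ge1$ such that
$$
d(x,y)\le L\,d(g^n_\omega x,g^n_\omega y)\quad\text{whenever }
d(g^n_\omega x,g^n_\omega y)<r\ .
$$
The \emph{contraction rate} is
$$
\chi=\inf_{n\ge1,\ r>0}\ \frac1n\int\log L_{n,r}\,dm\ \in[0,\infty)\ .
$$
For $C^1$ diffeomorphisms of a closed submanifold, $L_{n,r}(z)$ decreases to
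$\max(1,\|(D_xg^n_\omega)^{-1}\|)$ as $r\to0$. So in that case
$\chi=\max(0,-\lambda_-)$, where $\lambda_-$ is the smallest Lyapunov exponent.

\subsection{Differentiation of measures}

Let $\alpha,\beta$ be measures on $\R^q$, and let $B(y,t)$ be the closed ball.
We use two consequences of the Besicovitch covering theorem
\cite[Chapter 2]{Mat}. First, for all $\lambda>0$,
$$
\alpha\Bigl\{y;\ \sup_{t>0}\frac{\beta(B(y,t))}{\alpha(B(y,t))}>\lambda\Bigr\}
\le\frac{C}{\lambda}\ ,
$$
where $C$ depends only on $q$. Second, for $\alpha$-almost every $y$, the same
ratio converges as $t\to0$ to the density of the part of $\beta$ that is
absolutely continuous with respect to $\alpha$. It follows that
\begin{equation}\label{eq:bes}
\int\lim_{t\to0}\log\frac{\alpha(B(y,t))}{\beta(B(y,t))}\,d\alpha(y)
=D(\alpha\|\beta)\ .
\end{equation}
We also use the mass distribution principle: if
$\liminf_{t\to0}\log\alpha(B(y,t))/\log t\ge c$ on a set of positive
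$\alpha$-measure, then $\supp\alpha$ has Hausdorff dimension at least $c$.

\subsection{Application to stable classes}

For one Lipschitz map, estimates of the following kind appear in \cite{FHYZ}.
The telescoping argument below goes back to Ledrappier \cite{L1}.

\begin{proposition}\label{prop:dim}
For $m$-almost every $z$,
$$
\chi\cdot\dim_HW(z)\ \ge\ h+\varphi\ .
$$
In particular $h+\varphi>0$ implies $\chi>0$.
\end{proposition}

\begin{proof}
We may assume that $h+\varphi>0$. Fix $0<a<h+\varphi$ and $b>\chi$. Since
$\dim_HW(z)\le q$, it is enough to show that $\dim_HW(z)\ge a/b$ almost surely.

Choose $n$ and $r$ with $\int\log L_{n,r}\,dm<nb$. This remains true when $r$
is decreased. Put $\alpha_z=g^n_\omega\kappa_z$, $\beta_z=\kappa_{F^nz}$ and
$$
u_r(z)=\inf_{0<t<r}\ \log
\frac{\alpha_z(B(g^n_\omega x,t))}{\beta_z(B(g^n_\omega x,t))}\ .
$$
Both measures are $\CS$-measurable, and the conditional law of $g^n_\omega x$
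given $\CS$ is $\alpha_z$. By the maximal inequality, the negative part of
$u_r$ is integrable. As $r$ decreases to $0$, monotone convergence,
\eqref{eq:bes} and \eqref{eq:div} show that $\int u_r\,dm$ increases to
$n\varphi(\CS)=n(h+\varphi)$.

We can therefore fix $r$ and an integrable function $u\le u_r$ with
$\int u\,dm>na$. Let $v=\log L_{n,r}+\eta$, where $\eta>0$ is chosen so that
$\int v\,dm=nb$. For $0<t<r$,
\begin{equation}\label{eq:step}
\kappa_{F^nz}\bigl(B(g^n_\omega x,t)\bigr)
\le e^{-u(z)}\,\alpha_z\bigl(B(g^n_\omega x,t)\bigr)
\le e^{-u(z)}\,\kappa_z\bigl(B(x,te^{v(z)})\bigr)\ .
\end{equation}

In the natural extension put $U_k=\sum_{i=1}^ku(z_{-in})$ and
$V_k=\sum_{i=1}^kv(z_{-in})$. Applying \eqref{eq:step} successively at
$z_{-n},\dots,z_{-kn}$ gives
$$
\kappa_{z_0}(B(x_0,t))\le e^{-U_k}\qquad\text{whenever }te^{V_k}<r\ .
$$
By the ergodic theorem for $T^{-n}$, the averages $U_k/k$ and $V_k/k$ converge
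almost surely to finite limits $\bar u$ and $\bar v\ge\eta$. The function
$b\bar u-a\bar v$ has positive integral, so $\bar u/\bar v>a/b$ on a set of
positive measure. For small $t$ let $k$ be the largest integer with
$te^{V_k}<r$. Then $\log(1/t)/k\to\bar v$ as $t\to0$, and on this set
$$
\liminf_{t\to0}\frac{\log\kappa_{z_0}(B(x_0,t))}{\log t}
\ge\frac{\bar u}{\bar v}>\frac ab\ .
$$

Condition on $\CS$ and apply the mass distribution principle. We obtain a set
$E$ with $m(E)>0$ such that $\dim_HW(z)\ge\dim_H\supp\kappa_z\ge a/b$ for
$z\in E$. Now $W(z)=(g^k_\omega)^{-1}W(F^kz)$, and $(g^k_\omega)^{-1}$ is
almost surely Lipschitz. So $\dim_HW(F^kz)\ge\dim_HW(z)$. As $T$ is ergodic,
almost every orbit has $z_{-k}\in E$ for some $k\ge0$, and then
$\dim_HW(z_0)\ge a/b$.
\end{proof}

\begin{remark}
For $C^1$ diffeomorphisms with $\lambda_-\ge0$, the Proposition gives
$g_\omega m_\omega=m_{\theta\omega}$ almost surely. This is the invariance
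principle of \cite{L2} and \cite{AV} for an ergodic measure. When
$h+\varphi>0$, it gives stable sets of positive dimension in a regularity class
where the stable manifold theorem fails. The inequality is an equality for a
hyperbolic automorphism of the $2$-torus with Haar measure.
\end{remark}

\end{document}
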